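\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\G}{\mathbb G}
\newcommand{\one}{\mathbf 1}\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{Rado's criterion for non-diagonal inhomogeneous equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be an integer polynomial in many variables whose leading form is non-singular and not diagonal. Its lower-order terms are arbitrary. We prove a Hasse principle: every finite colouring of $[N]$ has the expected order of monochromatic zeros of $P$ if and only if the corresponding statement holds over the reals and modulo the powers of each prime. Under an explicit transversality assumption, we deduce an algebraic and decidable characterisation of partition regularity. It asks for Rado's condition at infinity and, for each prime $p$, on the tangent hyperplane at some constant $p$-adic solution. The main local input is that the measurable form of Schur's theorem over $\Q_p$ survives every analytic perturbation.
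\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An equation is \emph{partition regular} if it has a non-constant monochromatic solution in every finite colouring of $\N$. Rado \cite{Rad} proved that $c_1x_1+\dots+c_sx_s=0$, with $s\ge3$ and all $c_i\neq0$, is partition regular precisely when some non-empty collection of the coefficients sums to zero. Chow, Lindqvist and Prendiville \cite{CLP} showed that the same test applies to $c_1x_1^k+\dots+c_sx_s^k=0$ once $s$ is large in terms of $k$. Their equation is both diagonal and homogeneous. We study equations with neither property. Here is a sample result.

\begin{theorem}[A form equal to a linear form]\label{sample}
Let $F$ be a non-singular, non-diagonal integral form of degree $d\ge2$ in $s\ge100d\,12^d$ variables, with $F(1,\dots,1)=0$. Let $c_1,\dots,c_s$ be non-zero integers with non-zero sum. Then
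\[
F(x_1,\dots,x_s)=c_1x_1+\dots+c_sx_s
\]
is partition regular if and only if $\sum_{i\in I}c_i=0$ for some non-empty $I\subset[s]$.
\end{theorem}

The statement becomes false if diagonal forms are allowed (Remark \ref{diagonal}). Our general results concern the following class.

\begin{definition}[Admissible]
Let $P\in\Z[x_1,\dots,x_s]$ have degree $d\ge2$ and leading form $F$. Call $P$ \emph{admissible} if $s\ge100d\,12^d$, if $\{x\in\C^s:\nabla F(x)=0\}$ has dimension at most $s/6$, and if $F$ is not of the shape $\sum_ia_ix_i^d$.
\end{definition}

Write $\one_I\in\{0,1\}^s$ for the indicator vector of $I\subset[s]$, and $\one=\one_{[s]}$. A \emph{Boolean zero} of $F$ is a zero $\one_I$ with $I\ne\emptyset$. It is \emph{regular} if $\partial_iF(\one_I)\neq0$ for some $i\in I$. Put
\[
P_0(t)=P(t\one),\qquad P_i(t)=(\partial_iP)(t\one)\quad(1\le i\le s).
\]

\begin{definition}[Transverse]
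Call $P$ \emph{transverse} if both of the following hold.
\begin{itemize}
\item $P_0$ is non-zero, has no complex root of multiplicity greater than two, and shares no root with any of $P_1,\dots,P_s$.
\item If $F$ has a Boolean zero, then it has a regular one.
\end{itemize}
\end{definition}

\begin{theorem}[Rado's criterion for polynomials]\label{rado}
Let $P$ be admissible and transverse. Then $P=0$ is partition regular if and only if
\begin{enumerate}
\item[(i)] the leading form $F$ has a Boolean zero; and
\item[(ii)] for each prime $p$ there are $\xi\in\Z_p$ and $\emptyset\neq I\subsetneq[s]$ with
\[
P_0(\xi)=0\qquad\text{and}\qquad\sum_{i\in I}P_i(\xi)=0.
\]
\end{enumerate}
In that case every $r$-colouring of $[N]$ has $\gg_{P,r}N^{s-d}$ monochromatic solutions, once $N$ is large in terms of $P$ and $r$.
\end{theorem}

Both $\xi$ and $I$ may vary with $p$. Recall that an integer polynomial is \emph{intersective} if it has a root modulo every positive integer. Condition (ii) says that $\prod_{\emptyset\ne I\subsetneq[s]}\gcd(P_0,\sum_{i\in I}P_i)$ is intersective. This can be tested by an algorithm \cite{BB}, so partition regularity is decidable for the equations of Theorem \ref{rado}.

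Behind the criterion is a local--global principle which needs no transversality.

\begin{definition}[Supersaturated]\label{supdef}
We say that $P$ is \emph{supersaturated} over $\N$, at a prime $p$, or at $\infty$, if for each $r$ there are $c>0$ and $n_0$ such that the corresponding statement below holds for all $n\ge n_0$.
\begin{itemize}
\item[$(\N)$] Each $r$-colouring of $[n]$ has at least $cn^{s-d}$ monochromatic zeros of $P$.
\item[$(p)$] Each $r$-colouring of $\Z/p^n\Z$ has at least $cp^{n(s-1)}$ monochromatic zeros of $P$.
\item[$(\infty)$] In each measurable $r$-colouring of $[0,1]$, the monochromatic $x\in[0,1]^s$ with $|F(x)|\le1/n$ have volume at least $c/n$.
\end{itemize}
\end{definition}

\begin{theorem}[Hasse principle for supersaturation]\label{hasse}
An admissible polynomial is supersaturated over $\N$ if and only if it is supersaturated at $\infty$ and at every prime.
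\end{theorem}

This also reaches natural equations which are not transverse.

\begin{corollary}\label{examples}
Let $F$ be a non-singular admissible form of degree $d$.
\begin{enumerate}
\item[(a)] If $F$ has a regular Boolean zero, then $F(x)-y$ is supersaturated over $\N$. In particular, every finite colouring contains a monochromatic configuration $\{x_1,\dots,x_s,F(x)\}$.
\item[(b)] If $F(\one)=0$ and $f\in\Z[y]$ has degree less than $d$, then $F(x)=f(y)$ is partition regular if and only if $f$ is intersective.
\end{enumerate}
\end{corollary}

To pass from Theorem \ref{hasse} to Theorem \ref{rado} we must control the terms of $P$ beyond its tangent hyperplane. We do this with the following result.

\begin{theorem}[Non-linear Schur theorem]\label{schur}
Let $\phi(x,z)=x+\gamma z+\cdots$ be a power series over $\Q_p$, convergent near the origin, where $\gamma\ne0$ and the omitted terms have degree at least two. Let $\Q_p$ be finitely and measurably coloured. Then in every neighbourhood of the origin, the pairs $(x,z)$ for which $x$, $z$ and $\phi(x,z)$ share a colour form a set of positive measure.
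\end{theorem}

\subsection{Non-triviality}
An admissible polynomial has $O(N^{s-d-1})$ zeros in $[N]^s$ with a repeated coordinate (Lemma \ref{trivial}). Supersaturation over $\N$ therefore yields monochromatic solutions whose coordinates are all distinct.

\subsection{Previous work}
Frankl, Graham and R\"odl \cite{FGR} proved supersaturation for linear systems. Its analogue for $k$th powers was posed as a problem in \cite{CLP}, and obtained for squares by Prendiville \cite{Pre}. Chapman \cite{Cha} treated systems of diagonal forms. The closest predecessor of Theorem \ref{rado} is due to Chapman and Chow \cite{CC}, who characterise partition regularity and prove supersaturation for $a_1f(x_1)+\dots+a_sf(x_s)=b$. Intersectivity already appears in their answer. These works need far fewer variables than we do, and their equations are disjoint from ours.

For general polynomials, Di Nasso and Luperi Baglini \cite{DL} and Barrett, Lupini and Moreira \cite{BLM} found necessary conditions by examining real and $p$-adic leading digits. The colourings in \S\ref{necessity} are of this kind. Sufficiency is proved in \cite{BLM} for two families of ternary quadratics, building on Moreira \cite{Mor}. Zhao \cite{Zha} handled non-diagonal quadratic forms which are translation invariant.

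Our proofs draw on several known ideas. Chow, Prendiville and Vazquez \cite{CPV} advocate splitting a combinatorial Diophantine problem into real, $p$-adic and combinatorial factors. Our minor arc estimate uses Birch's form of Weyl differencing \cite{Bir}, together with the technique of partitioning the variables and removing weights by Cauchy--Schwarz, developed for primes by Cook and Magyar \cite{CM} and Liu and Zhao \cite{LZ}. Lemma \ref{smoothing} is a $p$-adic counterpart of Christ's smoothing inequality for curved webs \cite{Chr}, and follows his strategy of local Fourier expansion and sublevel set estimation. Modelling a non-linear colouring problem on a compact group is familiar from Green and Sanders \cite{GS} and Lindqvist \cite{Lin}.

\subsection{Notation}
We put $[N]=\{1,\dots,N\}$, $\T=\R/\Z$ and $e(x)=e^{2\pi ix}$. The distance from $x$ to $\Z$ is $\|x\|$, and $\E$ denotes an average. Compact groups carry Haar probability measure. We fix a character $\psi$ of $\Q_p$ with kernel $\Z_p$.

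A \emph{weight} is a measurable function bounded in modulus by $1$. The weights on each space below form a compact metrisable set in the weak-$*$ topology. Implied constants never depend on weights. For a multilinear form $T$ we abbreviate $T(f,\dots,f)$ to $T(f)$. A point is in the \emph{support} of a set, or of a non-negative function, if all of its neighbourhoods carry positive mass.

\section{Methods}

For $\alpha\in\T$ define the \emph{height}
\[
H(\alpha)=\min_{q\in\N}\max\{q,\,N^d\|q\alpha\|\}.
\]
For a diagonal equation, a colour class can correlate with $e(\alpha x^d)$ at a frequency of large height, and this affects the number of solutions. A single mixed monomial in the leading form removes the effect.

\begin{proposition}[Minor arcs with arbitrary weights]\label{minor}
Let $P$ be admissible. There is $\eta>0$ such that for all $Q\geq1$ and all weights $f_1,\dots,f_s$ on $[N]$, the sum
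\[
S(\alpha)=\E_{x\in[N]^s}f_1(x_1)\cdots f_s(x_s)e(\alpha P(x))
\]
satisfies $N^d\int_{H(\alpha)>Q}|S(\alpha)|\dd\alpha\ll Q^{-\eta}$.
\end{proposition}

The proof is in the appendices. In Part \ref{p1} we use it to show that the normalised count of solutions depends only on the weak limit of the colouring on $[0,1]\times\prod_p\Z_p$. The places can then be separated one at a time: we colour a point by the approximate position of its fibre colouring in a compact space. This gives Theorem \ref{hasse}.

In Part \ref{p2} we reduce the local problems to Theorem \ref{schur}, using Lebesgue's density theorem.

Part \ref{p3} proves Theorem \ref{schur}. One cannot just zoom in and discard the higher-order terms, since at distance $\lambda$ from the origin the colouring may oscillate on the scale $\lambda^2$, or on any finer scale. Instead we choose a separate coordinate for each variable, making the equation as nearly linear as possible. Curvature suppresses the frequencies that are much too high for this approximation. The other frequencies are recorded in a compact group, on which the equation becomes an inhomogeneous linear one.

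\section{Open problems}

\subsection{The number of variables}
Our lower bound for $s$ is exponential in $d$ and has not been optimised. It would be desirable to reach Birch's range $s>(d-1)2^d$ for non-singular leading forms.

\subsection{Degenerate equations}
Theorem \ref{hasse} applies to all admissible polynomials, but we have made its local conditions explicit only for transverse ones. Is there an algebraic description in general? If every finite colouring has a Zariski dense set of monochromatic zeros of an admissible $P$, must $P$ be supersaturated?

\subsection{Systems}
For several equations, one expects Rado's columns condition on the Jacobian to appear in place of (ii). Proving this seems to require a higher-order version of Theorem \ref{schur}.

\part{The Hasse principle}\label{p1}

In this part $P$ is admissible, and we assume Proposition \ref{minor}.

\section{An adelic counting operator}

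Put $X_\infty=[0,1]$, $X_p=\Z_p$ and $X=[0,1]\times\widehat\Z$, where $\widehat\Z=\prod_p\Z_p$. For a tuple $f=(f_1,\dots,f_s)$ of weights on $X$, and for $(\beta,b)\in\R\times\Q/\Z$, define
\[
\mathcal S(f;\beta,b)=\int_{X^s}\prod_if_i(t_i,z_i)\;e\big(\beta F(t)+bP(z)\big)\dd t\dd z.
\]
Let $q(b)$ be the order of $b$, and let $H(\beta,b)=q(b)\max\{1,|\beta|\}$.

We say that weights $g_N$ on $[N]$ \emph{converge} to a weight $g$ on $X$ if
\[
\E_{n\in[N]}g_N(n)\varphi(n/N,n)\to\int_Xg\varphi
\]
for each continuous $\varphi$. The points $(n/N,n)$ equidistribute in $X$. Hence every sequence of weights has a convergent subsequence. Moreover, if $g$ is continuous almost everywhere, then the samples $g(n/N,n)$ converge to $g$.

\begin{lemma}[Counting lemma]\label{counting}
For all tuples of weights $f$ on $X$ and all $Q\ge1$,
\begin{equation}\label{tail}
\sum_b\int_{H(\beta,b)>Q}|\mathcal S(f;\beta,b)|\dd\beta\ll Q^{-\eta}.
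\end{equation}
If weights $f_{i,N}$ converge to $f_i$ along some sequence of $N$, then along this sequence
\[
N^{d-s}\sum_{P(x)=0}\prod_if_{i,N}(x_i)\to T(f):=\sum_b\int_\R\mathcal S(f;\beta,b)\dd\beta.
\]
\end{lemma}

\begin{proof}
Fix $Q$. For large $N$, the map $(\beta,b)\mapsto b+\beta N^{-d}$ is a bijection from $\{H(\beta,b)\le Q\}$ to $\{H(\alpha)\le Q\}$. If the weights converge then $S(b+\beta N^{-d})\to\mathcal S(f;\beta,b)$, because $N^{-d}P(x)=F(x/N)+O(1/N)$.

Apply this to samples of continuous weights. By Proposition \ref{minor} and bounded convergence, we get \eqref{tail} with the integral restricted to $Q<H\le Q'$, uniformly in $Q'$. This restricted estimate extends to all weights by approximation in $L^1$, and we let $Q'\to\infty$. Finally, the normalised count equals $N^d\int_\T S(\alpha)\dd\alpha$. Truncating at height $Q$ shows that it is $T(f)+O(Q^{-\eta})+o(1)$ for each $Q$.
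\end{proof}

Define continuous, non-negative kernels on $X_v^s$ by
\[
K_{\infty,n}(t)=n\max\{0,1-n|F(t)|\},\qquad K_{p,n}(z)=p^n1_{p^n\mid P(z)},
\]
and put $T_{v,n}(f)=\int_{X_v^s}K_{v,n}\prod_if_i$. Fourier inversion gives
\begin{equation}\label{inversion}
K_{\infty,n}=\int_\R\Big(\frac{\sin(\pi\beta/n)}{\pi\beta/n}\Big)^2e(\beta F)\dd\beta,
\qquad m1_{m\mid P}=\sum_{mb=0}e(bP).
\end{equation}

\begin{lemma}[Local operators]\label{local}
\leavevmode
\begin{enumerate}
\item[(a)] For each place $v$, the form $T_{v,n}(f)$ tends to a limit $T_v(f)$, uniformly over tuples of weights on $X_v$. The limit is jointly weak-$*$ continuous.
\item[(b)] There is a constant $\sigma_v$ such that $T(f)=\sigma_vT_v(f)$ whenever the weights depend only on the coordinate at $v$.
\item[(c)] If $m$ has no prime factor up to $w$, then for weights $f_i$ on $\prod_{p>w}\Z_p$,
\[
\int m1_{m\mid P}\prod_if_i=\prod_i\int f_i+O(w^{-\eta}).
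\]
\end{enumerate}
\end{lemma}

\begin{proof}
For weights on $\widehat\Z$ we have $\mathcal S(f;\beta,b)=\mathcal S(1;\beta,0)\mathcal S(f;0,b)$, and the first factor has modulus at least $1/2$ for small $\beta$. So \eqref{tail} implies
\[
\sum_{q(b)>Q}|\mathcal S(f;0,b)|\ll Q^{-\eta}.
\]
With \eqref{inversion}, this proves (c). It also shows that $T_{p,n}(f)$ converges uniformly to the sum of $\mathcal S(f;0,b)$ over $b$ of $p$-power order. The term $b=0$ of \eqref{tail} likewise shows that $T_{\infty,n}(f)$ converges uniformly to $\int\mathcal S(f;\beta,0)\dd\beta$.

Each $T_{v,n}$ is weak-$*$ continuous, since its kernel is a uniform limit of finite sums of product functions. This gives (a). For (b), factorise $\mathcal S$ into its part at $v$ and its part away from $v$, using the Chinese remainder theorem. All the resulting sums converge absolutely by \eqref{tail}.
\end{proof}

A \emph{fractional $r$-colouring} is a tuple of non-negative weights $g_1,\dots,g_r$ with sum $1$.

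\begin{lemma}[Positivity suffices]\label{positivity}
The following are equivalent.
\begin{enumerate}
\item[(a)] $P$ is supersaturated at $v$.
\item[(b)] Each finite measurable colouring of $X_v$ has a class $C$ with $T_v(1_C)>0$.
\item[(c)] For each $r$, the infimum of $\sum_jT_v(g_j)$ over fractional $r$-colourings of $X_v$ is positive.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume (a). For $v=\infty$, (b) follows from $K_{\infty,n}\ge\frac n21_{|F|\le1/(2n)}$. For $v=p$, give each residue class modulo $p^n$ a colour which occupies at least $1/r$ of it. Then $\sum_CT_{p,n}(1_C)\ge r^{-s}c$ for large $n$, and (b) follows.

Assume (b). The sets $\{g_j\ge1/r\}$ cover $X_v$, and $T_v$ is monotone on non-negative weights. So $\sum_jT_v(g_j)>0$ for every fractional colouring. By weak-$*$ compactness and continuity, the infimum is attained. This is (c).

Finally, (c) implies (a) by uniform convergence, since $K_{\infty,n}\le n1_{|F|\le1/n}$.
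\end{proof}

\section{Induction on places}

For a finite set $V$ of places, put $X_V=\prod_{v\in V}X_v$ and $K_{V,n}=\prod_{v\in V}K_{v,n}$.

\begin{lemma}[Product lemma]\label{product}
Suppose that $P$ is supersaturated at each place in $V$. Then for every finite measurable colouring of $X_V$,
\[
\liminf_{n\to\infty}\int_{X_V^s}K_{V,n}1_{\mathrm{monochromatic}}>0.
\]
\end{lemma}

\begin{proof}
The case $V=\emptyset$ is trivial. Let $V=V'\cup\{v\}$ with $v\notin V'$, and let the colour classes be $C_1,\dots,C_r$. Let $\mathcal D$ be the compact metrisable space of fractional $r$-colourings of $X_v$. The function
\[
(g^1,\dots,g^s)\mapsto\sum_jT_v(g^1_j,\dots,g^s_j)
\]
is continuous on $\mathcal D^s$. By Lemma \ref{positivity}, it is at least $3c$ on the diagonal, for some $c>0$. We can therefore partition $\mathcal D$ into finitely many Borel cells so that the function is at least $2c$ whenever its arguments share a cell. By uniform convergence, the same expression with $T_{v,n}$ is then at least $c$ for all large $n$.

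Colour $y\in X_{V'}$ by the cell containing $(1_{C_j}(y,\cdot))_j$. This colouring is finite, and measurable by Fubini's theorem. Integrating over $X_v^s$ first, we see that the integral in the lemma is at least $c$ times the corresponding integral for the new colouring of $X_{V'}$. The result follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hasse}]
Suppose that $P$ is supersaturated at every place but not over $\N$. For some $r$ there is a sequence of $r$-colourings of intervals $[N]$ with $o(N^{s-d})$ monochromatic solutions. Pass to a convergent subsequence. By Lemma \ref{counting} we obtain a fractional colouring $g_1,\dots,g_r$ of $X$ with $\sum_jT(g_j)=0$.

Choose $w$ so that the error in Lemma \ref{local}(c) is at most $\frac12r^{-s}$, and let $V$ consist of $\infty$ and the primes up to $w$. Colour $y\in X_V$ by the least $j$ with $\int g_j(y,z)\dd z\ge1/r$, where $z$ runs over $\prod_{p>w}\Z_p$. Integrating over the large primes first gives, for $n\geq w$,
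\[
\sum_j\int_{X^s}K_{\infty,n}\prod_{p\le n}K_{p,n}\prod_ig_j(x_i)\dd x\ \ge\ \tfrac12r^{-s}\int_{X_V^s}K_{V,n}1_{\mathrm{monochromatic}}.
\]
The left side tends to $\sum_jT(g_j)=0$ by \eqref{tail} and \eqref{inversion}. This contradicts Lemma \ref{product}.

Conversely, let $P$ be supersaturated over $\N$, and fix $v$ and $r$. Take an $r$-colouring of $X_v$ whose classes are finite unions of intervals or residue classes. Sampling it and applying Lemmas \ref{counting} and \ref{local}(b) gives $\sigma_v\sum_CT_v(1_C)\ge c$, where $c>0$ is independent of the colouring. By continuity this holds for all measurable $r$-colourings. Hence some $T_v(1_C)$ is non-zero, and so positive. Lemma \ref{positivity} completes the proof.
\end{proof}

\part{Rado's criterion}\label{p2}

\section{Necessary conditions}\label{necessity}

\begin{proof}[Proof of necessity in Theorem \ref{rado}]
Let $L$ be a large integer.

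Suppose that (i) fails. Colour $n$ by $\lfloor L\log n\rfloor$ modulo $L^2$. If $x$ is monochromatic with largest coordinate $t$, then $x=t(\one_I+O(1/L))$ for some $I\neq\emptyset$. Hence
\[
P(x)=t^d\big(F(\one_I)+O(1/L)+O(1/t)\big),
\]
which is non-zero for large $t$. After we give each small integer its own colour, all monochromatic solutions are constant.

Suppose that (ii) fails at $p$. By compactness there is $K\ge L$ such that $P_0(n)\equiv0\pmod{p^K}$ forces $n\equiv\xi\pmod{p^L}$ for a root $\xi\in\Z_p$ of $P_0$. Colour $n$ by its residue modulo $p^K$, and by the following data for each root $\xi\in\Z_p$. Record whether $n=\xi$. If not, write $n-\xi=p^\nu u$ with $u$ a unit, and record $\nu\bmod L$ and $u\bmod p^L$. If $\xi$ is a double root, say $P_0(\xi+t)=bt^2+\cdots$ with $b\neq0$, then also record, for each $i$, which of $L$ equal arcs of the circle contains
\[
\psi\big(c_i(n-\xi)/(bp^{2\nu+1})\big),\qquad\text{where }c_i=P_i(\xi).
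\]

Let $x$ be a non-constant monochromatic solution. There is a root $\xi$ for which all $y_i=x_i-\xi$ are non-zero multiples of $p^L$. Let $t=p^\nu u$ be one of the $y_i$ of largest $p$-adic size. Then $y\in t(\one_I+p^L\Z_p^s)$ for some $I\ne\emptyset$. Taylor expansion of $P$ gives $\sum_{i\in I}c_i\equiv0\pmod{p^L}$, so this sum vanishes if $L$ is large. As (ii) fails, $I=[s]$. Thus $P_0'(\xi)=\sum_ic_i=0$, and $\xi$ is a double root by transversality.

The expansion to second order now reads
\[
\sum_ic_iy_i\in-t^2(b+p^L\Z_p).
\]
So $\prod_i\psi(c_iy_i/(bp^{2\nu+1}))$ is a primitive $p$th root of unity. But the $x_i$ have the same colour, so this product is within $2\pi s/L$ of $\prod_i\psi(c_it/(bp^{2\nu+1}))=1$. This is impossible for large $L$.
\end{proof}

\begin{remark}[Non-diagonality is needed]\label{diagonal}
If $c=\sum_ic_i\ne0$, then
\[
x_1^2+\dots+x_{s-1}^2-(s-1)x_s^2=c_1x_1+\dots+c_sx_s
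\]
is never partition regular. Put $Y(n)=\exp(\lfloor L\log n\rfloor/L)$. The only Boolean zero of the left side is $\one$, so under the first colouring above the coordinates of a non-constant monochromatic solution share a value $Y$ of $Y(n)$. Colour $n$ further by the arc containing $e(n^2/(2cY(n)))$. After division by $2cY$, the left side is within $O(1/L)$ of an integer, whereas the right side is $\frac12+O(1/L)$.
\end{remark}

\section{Deducing partition regularity}

Here $P$ is admissible, and we assume Theorem \ref{schur}. We first show that one well-placed solution gives local positivity.

\begin{lemma}[Thickening a solution]\label{thicken}
Let $G=F$ if $v=\infty$, and $G=P$ otherwise. Let $C\subset X_v$ be measurable, and let $y$ be a zero of $G$ with every coordinate in the support of $C$. Suppose that for two indices $i$ we have $\partial_iG(y)\ne0$ and $y_i$ is a Lebesgue density point of $C$. Then $T_v(1_C)>0$.
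\end{lemma}

\begin{proof}
Let the indices be $1$ and $2$, and write $x'=(x_3,\dots,x_s)$. Near $y$, solve $G(x)=t$ as $x_1=\varphi(x_2,x',t)$. The map $\varphi(\cdot,y',0)$ is a local diffeomorphism taking $y_2$ to $y_1$. Both are density points, so for a small ball $B$ about $y_2$ the integral
\[
\int_B1_C(x_2)1_C(\varphi(x_2,x',t))\dd x_2
\]
is positive at $(x',t)=(y',0)$. It is continuous there, as one sees by approximating $1_C$ in $L^1$ by continuous functions. It is therefore bounded below nearby.

In $T_{v,n}(1_C)$, change variables from $x_1$ to $t$. The Jacobian is bounded above and below, the kernel is a probability density in $t$ concentrating at $0$, and the $x'\in C^{s-2}$ near $y'$ have positive measure. So $T_{v,n}(1_C)$ is bounded away from zero for large $n$.
\end{proof}

\begin{proposition}[Local sufficient conditions]\label{sufficient}
If $F$ has a regular Boolean zero, then $P$ is supersaturated at $\infty$. It is supersaturated at $p$ if there are $\xi\in\Z_p$ and $I\subset[s]$ satisfying either of the following.
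\begin{enumerate}
\item[(a)] $P(\xi\one+t\one_I)$ vanishes identically in $t$, and for some $i\in I$ the polynomial $\partial_iP(\xi\one+t\one_I)$ does not.
\item[(b)] $P_0(\xi)=0$ and $\sum_{i\in I}P_i(\xi)=0$, while $P_i(\xi)\ne0$ for some $i\in I$ and for some $i\notin I$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take a finite measurable colouring of $X_v$. By Lemma \ref{positivity}, it suffices to apply Lemma \ref{thicken} to some class $C$.

At $\infty$, let $\one_I$ be a regular zero. Choose $C$ with $0$ in its support, and a density point $t>0$ of $C$. Put $y=t\one_I$. By Euler's identity $\sum_{i\in I}\partial_iF(y)=0$, so at least two terms are non-zero, as required.

In case (a), choose $C$ with $\xi$ in its support. Choose a density point $\xi+t$ of $C$ at which the given derivative is non-zero, and put $y=\xi\one+t\one_I$. Differentiating the identity in (a) gives $\sum_{i\in I}\partial_iP(y)=0$, and we finish as before.

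In case (b), write $c_i=P_i(\xi)$. Relabel so that $1,2\in I$, $s\notin I$ and $c_1c_2c_s\neq0$. Substitute
\[
y_1=\xi+y_0,\qquad y_i=\xi+x\quad(i\in I\setminus\{1\}),\qquad y_s=\xi+z,
\]
and $y_i=\xi$ for the other indices. Then $P(y)$ has no constant term and has linear part $c_1(y_0-x)+c_sz$. Near the origin its zeros are given by $y_0=\phi(x,z)$, with $\phi$ as in Theorem \ref{schur} and $\gamma=-c_s/c_1$.

Close enough to $\xi$, almost every point is a density point of its own colour class, and that class has $\xi$ in its support. Each of $x$, $z$ and $\phi$ pulls back null sets to null sets. Theorem \ref{schur} therefore gives arbitrarily small $x,z$ for which $\xi+x$, $\xi+z$ and $\xi+\phi(x,z)$ are density points of one such class. At the resulting zero $y$, both $\partial_1P$ and $\partial_2P$ are non-zero.
\end{proof}

\begin{proof}[Proof of Theorems \ref{rado} and \ref{sample}]
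If $P$ is transverse, then (i) supplies a regular Boolean zero and (ii) supplies case (b) at every prime. Theorem \ref{hasse} gives supersaturation over $\N$, and Lemma \ref{trivial} gives partition regularity. Necessity was proved in \S\ref{necessity}.

In Theorem \ref{sample}, the zero $\one$ is regular because $F$ is non-singular. Also $P_0(t)=-t\sum_ic_i$ and $P_i(0)=-c_i$. So $P$ is transverse, (i) holds, and (ii) is the stated condition.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
Both polynomials are admissible in $s+1$ variables, and their leading form has a regular Boolean zero. For (a), use Proposition \ref{sufficient}(a) with $\xi=0$ and $\one_I$ a regular zero of $F$. For (b), use it with $I=[s]$ and $\xi\in\Z_p$ a root of $f$. Conversely, a solution of $F(x)=f(y)$ whose coordinates are congruent modulo $q$ has $f(y)\equiv y^dF(\one)=0\pmod q$.
\end{proof}

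\part{A non-linear Schur theorem}\label{p3}

In this part $|\cdot|$ is the $p$-adic absolute value on $\Q_p$. The norm of a power series is the supremum of the absolute values of its coefficients. Implied constants may depend on $p$ and $\phi$.

\section{Normal form and smoothing}

\begin{lemma}[Normal form]\label{normal}
Put $(\gamma_1,\gamma_2,\gamma_3)=(1,1,\gamma)$. There are convergent series $\Phi_i(x)=\gamma_ix+\cdots$ such that, with $U=\Phi_1(x)$ and $Z=\Phi_3(z)$,
\[
\Phi_2(\phi(x,z))=\chi(U,Z)=U+Z+M(U,Z),\qquad M(U,0)=0.
\]
Either $M=0$, or $M$ vanishes to some exact order $m\ge3$ and $\chi_U/\chi_Z=1+W$, where $W$ has order $m-1$ and is divisible by $UZ$.
\end{lemma}

\begin{proof}
Let $\omega=\phi_x/\phi_z$, so $\omega(0,0)=1/\gamma$. Define the $\Phi_i$ by
\[
\Phi_1'(x)=\frac{\omega(x,0)}{\omega(0,0)},\qquad\Phi_3'(z)=\frac1{\omega(0,z)},\qquad\Phi_2(\phi(x,0))=\Phi_1(x).
\]
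Then $M$ has no linear terms and $M(U,0)=0$. Moreover
\[
\frac{\chi_U}{\chi_Z}=\frac{\omega(x,z)\,\omega(0,0)}{\omega(x,0)\,\omega(0,z)}
\]
equals $1$ on both axes, so $UZ$ divides $W$. We have $M_U-M_Z=W\chi_Z$. The operator $\partial_U-\partial_Z$ is injective on forms divisible by $Z$, since its kernel consists of polynomials in $U+Z$. Hence $M=0$ if $W=0$, and otherwise the order of $M$ exceeds that of $W$ by one.
\end{proof}

After dilating all the variables and the colouring by a fixed power of $p$, we may assume that $M$ has coefficients in $\Z_p$. For large $k$ put $\lambda=p^k$ and $\chi_k(u,w)=\lambda^{-1}\chi(\lambda u,\lambda w)$. If $M\neq0$, put $\eps=\lambda^{m-1}$, so that
\[
\chi_k=u+w+\eps M_k,\qquad\partial_u\chi_k/\partial_w\chi_k=1+\eps W_k.
\]
Here $M_k$ and $W_k$ have coefficients in $\Z_p$ and converge in norm to the lowest forms $M_*$ and $W_*$ of $M$ and $W$. The map $\chi_k$ is an isometry of $\Z_p$ in each variable. Define
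\[
\Lambda_k(f,g,h)=\iint_{\Z_p^2}f(u)g(\chi_k(u,w))h(w)\dd u\dd w.
\]
For $Q\in\{1,p,p^2,\dots\}$, let $g_Q$ be the part of the Fourier series of $g$ with frequencies $|\eps\theta|\le Q$. Equivalently, $g_Q$ is obtained by averaging $g$ over balls of radius $|\eps|/Q$.

\begin{lemma}[Smoothing]\label{smoothing}
Suppose that $M\ne0$. There is $c>0$ such that
\[
\Lambda_k(f,g-g_Q,h)\ll Q^{-c},
\]
uniformly in $Q$, in large $k$, and in weights $f,g,h$ on $\Z_p$.
\end{lemma}

\begin{proof}
Since $|\Lambda_k(f,g,h)|\le\|g\|_1$, it suffices by telescoping to treat $g'=g_Q-g_{Q/p}$ for $Q\ge p$. Let $B$ be the largest ball about $0$ whose radius $\rho\in p^{\Z}$ satisfies $\rho^2\le1/Q$. Then $\delta:=1/(Q\rho)\le(p/Q)^{1/2}$.

Let $a,b$ be the partial derivatives of $\chi_k$ at $(u,w)$. They are units. For $u',w'\in B$, Taylor expansion gives
\[
|\chi_k(u+u',w+w')-\chi_k(u,w)-au'-bw'|\le|\eps|/Q,
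\]
and $g'$ is unaffected by an error of this size. The characters of $B$ are indexed by $\theta\in\Q_p$ modulo $\{|\theta|\le1/\rho\}$. Fix representatives, and put $\hat f_u(\theta)=\E_{u'\in B}f(u+u')\psi(\theta u')$. Define $\hat h_w$ similarly.

In $\Lambda_k$, shift $(u,w)$ by $(u',w')$ and average over $B^2$. Expand $t\mapsto g'(\chi_k(u,w)+t)$ in a Fourier series on $B$. Only frequencies with $|\eps\theta|=Q$ occur, so Cauchy--Schwarz and Parseval give
\begin{equation}\label{packets}
|\Lambda_k(f,g',h)|^2\le4\iint\sum_{|\eps\theta|=Q}|\hat f_u(a\theta)|^2\,|\hat h_w(b\theta)|^2\dd u\dd w.
\end{equation}

Let $\mu$ be the measure with density $|\hat f_u(\theta_1)|^2$ on pairs $(u,\theta_1)$, and let $\nu$ have density $|\hat h_w(\theta_3)|^2$ on pairs $(w,\theta_3)$. Each has mass at most $1$. The representatives $\theta_1,\theta_3$ of $a\theta,b\theta$ differ from them by at most $1/\rho$. So the integral in \eqref{packets} is at most $(\mu\times\nu)(\mathcal E)$, where $\mathcal E$ is defined by
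\[
|\theta_1/\theta_3-1-\eps W_k(u,w)|\le|\eps|\delta.
\]
View $\mathcal E$ as a bipartite graph. By two applications of Cauchy--Schwarz, $(\mu\times\nu)(\mathcal E)^4$ is at most the measure of its $4$-cycles. Around a $4$-cycle the frequencies cancel, leaving $|D_k(u,u',w,w')|\le\delta$, where
\[
\eps D_k=(1+\eps W_k(u,w))(1+\eps W_k(u',w'))-(1+\eps W_k(u,w'))(1+\eps W_k(u',w)).
\]
Summing over the frequencies by Parseval, we obtain
\[
|\Lambda_k(f,g',h)|^8\ll\operatorname{meas}\{t\in\Z_p^4:|D_k(t)|\le\delta\}.
\]

The series $D_k$ converges in norm to
\[
D=W_*(u,w)+W_*(u',w')-W_*(u,w')-W_*(u',w).
\]
This is non-zero, as it reduces to $W_*(u,w)$ when $u'=w'=0$. Scale $D$ and $D_k$ by a fixed constant so that $D$ has norm $1$. For large $k$ they then have the same reduction modulo $p$.

We now use Weierstrass preparation \cite[\S2.2]{Bos}. After a substitution $t_i\mapsto t_i+t_4^{n_i}$ ($i\le3$), the series $D_k$ is a unit of absolute value $1$ times a monic polynomial in $t_4$. The substitution preserves measure, and both it and the degree $n$ depend only on the reduction. A monic polynomial of degree $n\ge1$ has size at most $\delta$ only within $\delta^{1/n}$ of a root. If $n=0$ then the set is empty for small $\delta$. So the measure above is bounded by a fixed positive power of $\delta$, up to a constant.
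\end{proof}

\section{A limit formula}

Fix a non-principal ultrafilter on the integers $k$. Limits in $k$, equality of sequences and boundedness of sequences are all understood along it.

If $M\ne0$, let $\Theta$ be the $\Q_p$-vector space of sequences $\theta=(\theta_k)$ in $\Q_p$ with $\eps\theta_k$ bounded, and put $\theta^*=\lim_k\eps\theta_k$. If $M=0$, let $\Theta$ consist of all sequences, and put $\theta^*=0$ and $M_*=0$. Let $\Theta_0$ be the subspace of bounded sequences. Note that $\theta^*=0$ on $\Theta_0$.

For a sequence $f=(f_k)$ of weights on $\Z_p$, let $f^\theta$ be the weak-$*$ limit of $f_k(u)\psi(\theta_ku)$. Then
\begin{equation}\label{modulate}
f^{\theta+\zeta}(u)=\psi\big(u\lim_k\zeta_k\big)f^\theta(u)\qquad(\zeta\in\Theta_0).
\end{equation}
Given finitely many $\theta$ which are distinct modulo $\Theta_0$, the characters $\psi(\theta_ku)$ are eventually orthogonal on any fixed ball. Bessel's inequality and Lebesgue differentiation show that $f^\theta\ne0$ for only countably many classes $\theta$, and that
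\begin{equation}\label{bessel}
\sum_{\theta\in\Theta/\Theta_0}|f^\theta(u)|^2\le1\qquad\text{almost everywhere.}
\end{equation}

\begin{lemma}[Limit formula]\label{limit}
For sequences of weights $f,g,h$ we have
\[
\lim_k\Lambda_k(f_k,g_k,h_k)=\iint\sum_{\theta\in\Theta/\Theta_0}f^\theta(u)\,g^{-\theta}(u+w)\,h^\theta(w)\,\psi(\theta^*M_*(u,w))\dd u\dd w.
\]
\end{lemma}

\begin{proof}
The summand is well defined by \eqref{modulate}, and the sum of its absolute values is at most $1$ by \eqref{bessel}. Suppose that $M\ne0$, and fix $Q$. With $\hat g_k(\vartheta)=\int g_k(u)\psi(-\vartheta u)\dd u$, we have
\[
\Lambda_k(f_k,(g_k)_Q,h_k)=\sum_{\vartheta\in\Q_p/\Z_p,\ |\eps\vartheta|\le Q}\hat g_k(\vartheta)R_k(\vartheta),
\]
where
\[
R_k(\vartheta)=\iint f_k(u)h_k(w)\psi(\vartheta(u+w))\,\psi(\eps\vartheta M_k(u,w))\dd u\dd w.
\]
The last factor is constant on products of balls of radius $1/Q$. Splitting into these products and applying Cauchy--Schwarz and Parseval gives $\sum_\vartheta|R_k(\vartheta)|\le Q$.

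For any $\delta>0$, the terms with $|\hat g_k(\vartheta)|\le\delta$ therefore contribute at most $\delta Q$. There are at most $\delta^{-2}$ other terms, and we can arrange these into finitely many sequences. The same bound $\delta Q$ holds for the sum of the limits along all the remaining sequences. We may thus pass to the limit term by term:
\[
\lim_k\Lambda_k(f_k,(g_k)_Q,h_k)=\sum_{|\theta^*|\le Q}\Big(\int g^{-\theta}\Big)\iint f^\theta(u)h^\theta(w)\psi(\theta^*M_*(u,w))\dd u\dd w.
\]
Here $\theta$ runs over $\Theta$ modulo the $\Z_p$-valued sequences, and the sum converges absolutely.

Each class modulo $\Theta_0$ contributes the terms $\theta+\zeta$ with $\zeta\in\Q_p/\Z_p$. By \eqref{modulate}, summing over $\zeta$ produces the Fourier series of $g^{-\theta}(u+w)$, which converges in $L^2$. This gives the required expression restricted to $|\theta^*|\le Q$. Now let $Q\to\infty$ and use Lemma \ref{smoothing}.

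If $M=0$ then $\sum_\vartheta|R_k(\vartheta)|\le1$, and the same argument works without truncation.
\end{proof}

\section{Modelling the colouring on a compact group}

We now prove Theorem \ref{schur}. Suppose that the monochromatic pairs form a null set near the origin. For each colour class $C$, define weights on $\Z_p$ by
\[
f_{i,k}(u)=1_C(\Phi_i^{-1}(\lambda u))\qquad(i=1,2,3).
\]
Then $\Lambda_k(f_{1,k},f_{2,k},f_{3,k})=0$ for large $k$. This remains true when $f_{1,k}$ and $f_{3,k}$ are restricted to arbitrary balls. Lemma \ref{limit} therefore gives, for almost all $(u,w)$,
\begin{equation}\label{vanish}
\sum_\theta f_1^\theta(u)f_2^{-\theta}(u+w)f_3^\theta(w)\psi(\theta^*M_*(u,w))=0.
\end{equation}

Choose a basis $e_j(x)=x^{m_j}+\cdots$ for the $\Q_p$-span of $\Phi_1,\Phi_2,\Phi_3$, with $1=m_1<\dots<m_n$. Write
\[
\Phi_i=\sum_jc_{ij}e_j,\qquad\mathbf c_i=(c_{i1},\dots,c_{in}),
\]
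so that $c_{i1}=\gamma_i$. Let $\mathbb K$ be the countable field generated by the $c_{ij}$. Choose a countable $\mathbb K$-subspace $\Theta'\subset\Theta$ which meets every class modulo $\Theta_0$ where some $f_i^\theta$ is non-zero, for some colour. Put
\[
\Theta_j=\{\theta\in\Theta':\lambda^{m_j-1}\theta_k\text{ is bounded}\}\qquad(1\le j\le n).
\]
Then $\Theta_1=\Theta'\cap\Theta_0$, and $\Theta_1\subset\Theta_j$. From now on, sums over $\theta$ run over a fixed set of representatives of $\Theta'/\Theta_1$.

\subsection{Letting $w$ tend to zero}
Call $w$ \emph{good} if \eqref{bessel} holds for $f_3$ at $w$, and \eqref{vanish} holds for almost all $u$. Almost every $w$ is good. Let $\mathcal H\subset\ell^2$ be the set of pointwise limits of $(f_3^\theta(w_l))_\theta$ along sequences of good points $w_l\to0$.

Along such a sequence each term of \eqref{vanish} converges in $L^1(\mathrm du)$, because translation is continuous and $M_*(u,0)=0$. Its $L^1$ norm is at most $\|f_1^\theta\|_2\|f_2^{-\theta}\|_2$, which is summable. So for each $h\in\mathcal H$,
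\begin{equation}\label{vanish2}
\sum_\theta f_1^\theta(u)f_2^{-\theta}(u)h(\theta)=0\qquad\text{for almost all }u.
\end{equation}
The set $\mathcal H$ is separable, and for almost all $u$ the left side is continuous in $h\in\ell^2$. Hence one exceptional null set serves for all $h\in\mathcal H$.

\subsection{Letting $u$ tend to zero}
Put $V=(\Theta')^n$ and $V_0=\Theta_1\times\dots\times\Theta_n$. To $v\in V$ attach the phases
\[
v_k(x)=\lambda^{-1}\sum_jv_{j,k}\,e_j(\lambda x),
\]
and let $A_C^v$ be the weak-$*$ limit of $1_C(\lambda x)\psi(v_k(x))$ on $\Z_p$. We need three properties, each valid for almost all $x$ near $0$. The neighbourhood in (c) may depend on $v$.
\begin{enumerate}
\item[(a)] The function $v\mapsto A^v_C(x)$ is positive definite on $V$.
\item[(b)] $A_C^{\theta\mathbf c_i}(x)=f_i^\theta(\gamma_ix)$ for $\theta\in\Theta'$.
\item[(c)] $\sum_CA_C^v(x)=1_{V_0}(v)$.
\end{enumerate}
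Property (a) holds because weak-$*$ limits preserve non-negativity and $V$ is countable. For (b), change variables: the map $x\mapsto\Phi_i(\lambda x)/(\gamma_i\lambda)$ is eventually an isometry of any given ball in $\Z_p$ onto itself.

For (c), the left side is the weak-$*$ limit of $\psi(v_k)$. If $v\in V_0$, then $v_k$ converges uniformly to a polynomial vanishing at $0$, so the limit is $1$ near $0$. If $v\notin V_0$, let $t_k$ be the largest of the numbers $v_{j,k}\lambda^{m_j-1}$. Then $|t_k|\to\infty$, and $v_k/t_k$ converges in norm to a polynomial $\pi$. This is non-constant, since the $m_j$ are distinct and positive. On any small enough ball about a point $x_0$ with $\pi'(x_0)\neq0$, the map $v_k/t_k$ is eventually a similarity of ratio $|\pi'(x_0)|$. The integral of $\psi(v_k)$ over this ball is therefore eventually zero. This proves (c).

Choose $x_l\to0$ outside all the null sets above, with $\gamma x_l$ good, for every colour at once. Passing to a subsequence, we may assume that
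\[
a_C(v)=\lim_{l\to\infty}A_C^v(x_l)
\]
exists for all $C$ and $v$. By (b), the function $h(\theta)=a_C(\theta\mathbf c_3)$ lies in $\mathcal H$. Apply \eqref{vanish2} at $u=x_l$. The coefficients $f_1^\theta(x_l)f_2^{-\theta}(x_l)$ are bounded in $\ell^1$ and converge pointwise, while $h$ vanishes at infinity. Hence, for every colour,
\begin{equation}\label{vanish3}
\sum_\theta a_C(\theta\mathbf c_1)\,a_C(-\theta\mathbf c_2)\,a_C(\theta\mathbf c_3)=0.
\end{equation}

\subsection{Solving the linear problem}
Let $\G_j$ be the dual of the countable discrete group $\Theta'/\Theta_j$. It is compact and metrisable, and is a $\mathbb K$-subspace of $\G:=\G_1$. Non-zero scalars preserve Haar measure.

By (a) and Bochner's theorem, each $a_C$ is the Fourier transform of a positive measure on the dual of $V$. By (c), these measures sum to Haar measure on $\G_1\times\dots\times\G_n$. So they have densities $g_C\ge0$ on this group, with $\sum_Cg_C=1$.

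Write points of the group as $(t,y)$, where $t\in\G$ and $y=(y_2,\dots,y_n)$. Put
\[
b_i(y)=\sum_{j\ge2}c_{ij}y_j\in\G,\qquad G^C_{i,y}(t)=g_C\big(\gamma_i^{-1}(t-b_i(y)),y\big).
\]
Then $a_C(\theta\mathbf c_i)=\iint G^C_{i,y}(t)\theta(t)\dd t\dd y$, where we regard $\theta$ as a character of $\G$. Define
\[
\Xi(G_1,G_2,G_3)=\iint_{\G^2}G_1(t)G_2(t+t')G_3(t')\dd t\dd t'.
\]
By Fourier expansion, \eqref{vanish3} states that for every $C$,
\begin{equation}\label{vanish4}
\iiint\Xi(G^C_{1,y},G^C_{2,y'},G^C_{3,y''})\dd y\dd y'\dd y''=0.
\end{equation}

The map $y\mapsto(G^C_{i,y})_{i,C}$ is measurable, with values in a separable Hilbert space. We can therefore fix $y$ such that every neighbourhood of its image has a preimage of positive measure, and such that $\sum_Cg_C(\cdot,y)=1$ almost everywhere. The form $\Xi$ is continuous on $L^2(\G)^3$, and the integrand in \eqref{vanish4} is non-negative. It follows that for every $C$,
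\begin{equation}\label{final}
0=\Xi(G^C_{1,y},G^C_{2,y},G^C_{3,y})=\iint g_C(t,y)\,g_C(t+\gamma t'+b,y)\,g_C(t',y)\dd t\dd t',
\end{equation}
where $b=b_1(y)-b_2(y)+b_3(y)$.

Choose $C$ so that $-\gamma^{-1}b$ lies in the support of $g_C(\cdot,y)$. The autocorrelation of $g_C(\cdot,y)$ is continuous, and positive at $0$. So $\int g_C(t,y)g_C(t+\gamma t'+b,y)\dd t>0$ for all $t'$ near $-\gamma^{-1}b$. This makes the right side of \eqref{final} positive, a contradiction. Theorem \ref{schur} is proved.\qed

\part{Appendices}
\appendix

\section{Weyl estimates}

For a form $G$ of degree $d\ge2$, let $\rk G$ be the codimension of the complex cone $\{\nabla G=0\}$. It is at most the number of variables occurring in $G$, and is positive if $G\neq0$. Codimension is subadditive under intersections of cones. Hence $\rk(G+G')\le\rk G+\rk G'$, and linear substitutions do not increase rank.

Put $\mathrm d\mu=N^d\dd\alpha$ on $\T$. Then $\mu\{H\le Q\}\ll Q^2$, and so
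\begin{equation}\label{heights}
\int_{H>Q}H^{-\sigma}\dd\mu\ll_\sigma Q^{2-\sigma}\qquad(\sigma>2).
\end{equation}
Set $\kappa=1/((d-1)2^d)$ and $\tau=2^{-d}\kappa$. The next lemma is Birch's estimate, with one extra squaring to remove logarithms.

\begin{lemma}\label{weyl}
Let $G$ be an integral form of degree $d$ in $n$ variables, and let $g$ be a real polynomial of degree less than $d$. Then
\[
\E_{x\in[N]^n}e(\alpha G(x)+g(x))\ll_GH(\alpha)^{-\kappa\rk G}.
\]
\end{lemma}

\begin{proof}
Let $\Psi$ be the symmetric $d$-linear form with $\Psi(x,\dots,x)=d!\,G(x)$. For $h=(h_1,\dots,h_{d-1})$ put $\Psi_i(h)=\Psi(h_1,\dots,h_{d-1},\mathbf e_i)$, where $\mathbf e_i$ is the $i$th standard basis vector. Call the average $S$. Weyl differencing \cite[Lemma 2.1]{Bir} followed by Cauchy--Schwarz gives
\[
|S|^{2^d}\ll N^{-n(d-1)}\sum_{|h|<N}\prod_i\min\{1,(N\|\alpha\Psi_i(h)\|)^{-2}\}.
\]
Divide $\T^n$ into half-open cubes of side $1/N$. The suprema of the product over these cubes have bounded sum. Fix $h_2,\dots,h_{d-1}$, and take differences of vectors $h_1$ which lie in the same orthant and map to the same cube. This yields
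\[
|S|^{2^d}\ll N^{-n(d-1)}\#\{|h|<N:\|\alpha\Psi_i(h)\|<1/N\text{ for all }i\}.
\]

We use Davenport's shrinking lemma \cite[Lemma 2.3]{Bir}. If $L_1,\dots,L_n$ are real linear forms with symmetric matrix, if $a>1$, and if $U(Z)$ counts the $x\in\Z^n$ with $|x|<Za$ and all $\|L_i(x)\|<Z/a$, then $U(Z_2)\ll_n(Z_2/Z_1)^nU(Z_1)$ for $0<Z_1\le Z_2\le1$. Applying this to each $h_j$ in turn gives, for $1\le Y\le N$,
\[
|S|^{2^d}\ll Y^{-n(d-1)}\#\{|h|<Y:\|\alpha\Psi_i(h)\|<Y^{d-1}N^{-d}\text{ for all }i\}.
\]

Take $Y=cH(\alpha)^{1/(d-1)}$ with $c>0$ small. Dirichlet's theorem gives $H(\alpha)\le N^{d/2}$, so $Y\le N$. If $Y<1$ the lemma is trivial. By the definition of height, each counted $h$ has all $\Psi_i(h)=0$. These equations define a cone of codimension at least $\rk G$, since its intersection with the diagonal $h_1=\dots=h_{d-1}$ is $\{\nabla G=0\}$. So the count is $O(Y^{n(d-1)-\rk G})$, and the lemma follows.
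\end{proof}

\begin{lemma}\label{trivial}
An admissible $P$ has $O(N^{s-d-1})$ zeros in $[N]^s$ with a repeated coordinate.
\end{lemma}

\begin{proof}
A form divisible by $x_i$ has rank at most $2$. After we fix $x_i=x_j$, the leading form in the other variables therefore has rank at least $5s/6-4>2/\kappa$. By orthogonality, Lemma \ref{weyl} and \eqref{heights}, there are $O(N^{s-2-d})$ solutions for each fixed value.
\end{proof}

From now on $\Psi$ is the symmetric multilinear form with $\Psi(x,\dots,x)=d!\,F(x)$. For $J=(J_1,\dots,J_d)$ with $J_t\subset[s]$, let $\Psi_J$ be its restriction to $\Z^{J_1}\times\dots\times\Z^{J_d}$. We regard this as a form of degree $d$ in $\sum_t|J_t|$ variables.

\begin{lemma}[Removing weights]\label{weighted}
Suppose that $J_1,\dots,J_d\subset A\subset[s]$ and $\bigcap_tJ_t=\emptyset$. Fix integer values for the variables outside $A$. For any weights $f_i$ on $[N]$,
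\[
\E_{x\in[N]^A}\prod_{i\in A}f_i(x_i)\,e(\alpha P(x))\ll H(\alpha)^{-\tau\rk\Psi_J},
\]
uniformly in the fixed values.
\end{lemma}

\begin{proof}
Extend the weights by zero. Replace $x$ by $x+h_1+\dots+h_d$ and average over $h_t\in[N]^{J_t}$. Only $O(N^{|A|})$ values of $x$ contribute. For fixed $x$, each weight is independent of some $h_t$. The same is true of each monomial in $P(x+h_1+\dots+h_d)-\Psi_J(h)$. After $d$ applications of Cauchy--Schwarz, the $2^d$th power of the modulus of the average over $h$ is at most
\[
\E_{h,h'}\,e\big(\alpha\Psi_J(h_1-h_1',\dots,h_d-h_d')\big).
\]
Apply Lemma \ref{weyl} for each fixed $h'$.
\end{proof}

\section{The minor arcs}

\begin{proof}[Proof of Proposition \ref{minor}]
By dyadic summation it suffices to bound $\int_{\mathcal A}|S|\dd\mu$, where $\mathcal A=\{Q<H\le2Q\}$.

Fix a monomial $x_{i_1}\cdots x_{i_d}$ of $F$ whose indices are not all equal. Partition $[s]$ into $U_1,U_2,U_3$, each of size at most $s/3+1$, so that these indices avoid $U_1$. Let $F_j$ be the restriction of $F$ to the variables in $U_j$. Call $J=(U_{j_1},\dots,U_{j_d})$ \emph{mixed} if the $j_t$ are not all equal.

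If some mixed $J$ has $\rk\Psi_J\ge3/\tau$, then $S\ll H^{-3}$ by Lemma \ref{weighted}, and \eqref{heights} finishes the proof. So suppose that there is no such $J$. The form $F-F_1-F_2-F_3$ is a sum of fewer than $3^d$ forms, each obtained from a mixed $\Psi_J$ by a linear substitution. Subadditivity gives, for each $j$,
\[
\rk F_j\ge\frac{5s}6-2\Big(\frac s3+1\Big)-\frac{3^{d+1}}\tau\ge20(d-1)^28^d=\frac{20}{\kappa\tau}.
\]
Here we used $s\ge100d\,12^d$. Thus $\kappa\rk F_j\ge\sigma:=2+18/\tau$.

For $u\in[N]^{U_1}$, let $S_u(\alpha)$ be the weighted average of $e(\alpha P)$ over the other variables. For $v\in[N]^{U_2}$, define $S_{u,v}(\alpha)$ in the same way. Write $|S|=\zeta S$ with $|\zeta(\alpha)|=1$, and apply Cauchy--Schwarz in $u$. This gives
\[
\Big(\int_{\mathcal A}|S|\dd\mu\Big)^2\le\int_{\mathcal A}\int_{\mathcal A}\big|\E_uS_u(\alpha)\overline{S_u(\beta)}\big|\dd\mu(\alpha)\dd\mu(\beta).
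\]
On expanding the integrand, the average over $u$ is unweighted and its phase has degree $d$ part $(\alpha-\beta)F_1$. By Lemma \ref{weyl}, the integrand is $O(H(\alpha-\beta)^{-\sigma})$.

Put $R=Q^{\tau/6}$. By \eqref{heights}, the pairs with $H(\alpha-\beta)>R$ contribute $O(Q^2R^{2-\sigma})=O(1/Q)$. For the other pairs use $2|S_u(\alpha)S_u(\beta)|\le|S_u(\alpha)|^2+|S_u(\beta)|^2$. We obtain
\begin{equation}\label{cs}
\Big(\int_{\mathcal A}|S|\dd\mu\Big)^2\ll R^2\,\E_u\int_{\mathcal A}|S_u|^2\dd\mu+\frac1Q.
\end{equation}
The same argument with $U_2$ gives, uniformly in $u$,
\[
\Big(\int_{\mathcal A}|S_u|\dd\mu\Big)^2\ll R^2\,\E_v\int_\T|S_{u,v}|^2\dd\mu+\frac1Q.
\]
By orthogonality, the integral over $\T$ is largest when all the weights equal $1$. It is then $O(1)$, by \eqref{heights} and Lemma \ref{weyl} applied to $F_3$. Hence $\int_{\mathcal A}|S_u|\dd\mu\ll R$.

Finally, apply Lemma \ref{weighted} with $J_t=\{i_t\}$. The form $\Psi_J$ is non-zero, so $S_u\ll Q^{-\tau}$ on $\mathcal A$. The right side of \eqref{cs} is therefore $O(R^3Q^{-\tau}+1/Q)=O(Q^{-\tau/2})$. The proposition follows with $\eta=\tau/4$.
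\end{proof}

\end{document}
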